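# The constant in Szemerédi's theorem on distinct products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M(N)$ be the maximum of $|A||B|$ over $A,B\subseteq\{1,\dots,N\}$ for which all products $ab$ are distinct. Szemerédi proved that $M(N)\ll N^2/\log N$. Erdős asked whether $M(N)\log N/N^2$ converges, and Erdős and Szemerédi conjectured that it tends to $1$. We disprove the conjecture and prove that the limit exists. The limit is a product of two variational constants, and it lies between $1.038$ and $14.4$.

## 1. Introduction

Call a pair $(A,B)$ of sets of positive integers *uniquely factorable* (UF) if $(a,b)\mapsto ab$ is injective on $A\times B$. Equivalently, $(a,b)\mapsto a/b$ is injective. Let $M(N)$ be the maximum of $|A||B|$ over UF pairs in $[1,N]$, and put
$$c(N)=M(N)\,\frac{\log N}{N^2}.$$

### Previous results

Szemerédi [7] proved Erdős's conjecture that $c(N)$ is bounded. Erdős and Szemerédi [5] gave a simpler proof.

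Taking $B$ to be the primes in $(N/K,N]$, with $K$ large, and $A$ the integers free of these primes gives $\liminf c(N)\ge1$. Erdős and Szemerédi [5] conjectured that this is sharp, that is, $c(N)\le1+o(1)$. Erdős [4] had asked whether $\lim c(N)$ exists and what its value is; see [3].

To my knowledge the conjecture and the existence of the limit were both open. The best explicit upper bound I know of is $\limsup c(N)\le 60$, from a 2026 formalisation reported at [3]. I quote this figure from memory and do not use it.

### New results

**Theorem 1.** We have $\liminf c(N)>1.038$. In particular, the Erdős–Szemerédi conjecture is false.

To describe the limit we need two constants. For a finite set $P$ of primes, let $\langle P\rangle$ be the set of positive integers with all prime factors in $P$, and put
$$Z_P=\prod_{p\in P}(1-1/p)^{-1},\qquad \Psi_P(x)=|\langle P\rangle\cap[1,x]|.$$

A *system* over a finite set $S$ of primes is a pair $(\mathcal U,\mathcal V)$ of finite nonempty collections of finite subsets of $\langle S\rangle$, such that every $(U,V)\in\mathcal U\times\mathcal V$ is UF. Define
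$$w(\mathcal U)=\int_1^\infty\max_{U\in\mathcal U}|U\cap[1,x]|\,\frac{dx}{x^2}=\sum_i\frac1{u_i},$$
where $u_i$ is the least $x$ at which the maximum reaches $i$. The $u_i$ are distinct elements of $\langle S\rangle$. Define $w(\mathcal V)=\sum_j1/v_j$ in the same way, and set
$$\kappa(S)=\sup_{(\mathcal U,\mathcal V)}\frac{w(\mathcal U)w(\mathcal V)}{Z_S},\qquad \kappa=\sup_S\kappa(S).$$

Next let $\Pi$ be the Poisson process on $(0,1]$ with intensity $d\mu=dt/t$. For a Borel set $T\subseteq(0,1]$, let $X_T$ be the sum of the points of $\Pi$ in $T$. With $\gamma$ denoting Euler's constant, set
$$\omega_T(u)=\mathbb P(u-X_T\in T),\qquad \Gamma=e^\gamma\sup_{T\sqcup T'=(0,1]}\omega_T(1)\,\omega_{T'}(1).$$

**Theorem 2.** The limit $\lim c(N)$ exists and equals $\kappa\Gamma$. Moreover $1.038<\kappa\Gamma<14.4$.

The proof rests on a structure theorem. Write $S_y$ for the set of primes up to $y$.

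**Theorem 3.** Let $N,y\ge2$, and let $(A,B)$ be a UF pair in $[1,N]$ with $|A||B|\ge N^2/\log N$. There is a partition $P\sqcup Q$ of the primes in $(y,N]$ such that all but $O(y^{-1/4}|A|)$ elements of $A$ lie in $\langle S_y\cup P\rangle$, and all but $O(y^{-1/4}|B|)$ elements of $B$ lie in $\langle S_y\cup Q\rangle$. The implied constants are absolute.

I do not obtain a closed form for $\kappa\Gamma$. I expect that $\Gamma=1$, but have not proved it.

### Origin of the ideas

The term "uniquely factorable" comes from the space-time codes of Xia, Zhang and Dumitrescu [8]. Their design makes one constellation uniquely factorable with two others at once. Our construction with integers is similar in this respect, and uses at each scale whichever partner is larger. This gives Theorem 1. Systems are the general form of this device, and Theorem 2 shows that, combined with a partition of the primes, they are asymptotically optimal.

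The pruning and the counting of common primes in Section 3 go back to [5, 7]. Section 4 uses the continuous approach to multiplicative functions of Wirsing, Halász and Granville–Soundararajan (see [6]), and the Poisson model for prime factors (see [1, 2]). The only arithmetic input is the prime number theorem with its classical error term, including the estimates of Chebyshev and Mertens.

Throughout, $L=\log N$.

## 2. Proof of Theorem 1

Let
$$A_0=\{n\text{ odd}:N/3<n\le N\}\cup\{n\text{ even}:1\le n\le N,\ \gcd(n,15)=1\}.$$
Then $|A_0|=(\frac13+\frac4{15})N+O(1)=\frac35N+O(1)$, and no element of $A_0$ is divisible by $6$ or by $10$. With $i,j\ge0$, put
$$G_1=\{3^i10^j\}=\{1,3,9,10,27,30,81,90,100,243,\dots\},$$
$$G_2=\{5^i\}\cup6G_1=\{1,5,6,18,25,54,60,125,162,180,\dots\}.$$

**Claim.** Both $(A_0,G_1)$ and $(A_0,G_2)$ are UF.

Let $r/s>1$ be a ratio, in lowest terms, of two elements of $G_1$ or of two elements of $G_2$. We must show that $rk$ and $sk$ cannot both lie in $A_0$.

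If one of $r,s$ is divisible by $6$ or $10$, this is immediate. Otherwise $s=1$ and $r$ is a power of $3$ or of $5$. If $k$ is even, then $rk$ is divisible by $6$ or $10$. If $k\in A_0$ is odd, then $rk\ge3k>N$. This proves the claim.

Let $V(x)$ be the larger of the sets $G_1\cap[1,x]$ and $G_2\cap[1,x]$, taking the first in a tie. The second has one more element than the first on $[6,9)$, $[25,27)$, $[60,81)$ and $[180,243)$. Since $\sum_{g\in G_1}1/g=5/3$,
$$\int_1^\infty|V(x)|\frac{dx}{x^2}\ge\frac53+\frac1{18}+\frac2{675}+\frac7{1620}+\frac7{4860}>\frac53+0.064.$$

Fix $K>1$ and let $N>K^2$. Put
$$B=\{ps:\ N/K<p\le N,\ p\text{ prime},\ s\in V(N/p)\}.$$
Obtain $A$ from $A_0$ by deleting the $O_K(N/L)$ integers that have a prime factor exceeding $N/K$.

Suppose $aps=a'p's'$. Each side has exactly one prime factor exceeding $N/K$, so $p=p'$. Then $s,s'\in V(N/p)$, and the claim gives $a=a'$ and $s=s'$. Thus $(A,B)$ is UF.

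By the prime number theorem,
$$|B|\sim\frac NL\int_1^K|V(x)|\frac{dx}{x^2}.$$
Letting $K\to\infty$ gives $\liminf c(N)\ge\frac35(\frac53+0.064)>1.038$. ∎

## 3. Proof of Theorem 3

Let $\psi_P(x)=\sum_{p\in P,\ p^k\le x}\log p$. Summing $\log n=\sum_{p^k\mid n}\log p$ over $n\in\langle P\rangle\cap[1,x]$ gives
$$\Psi_P(x)\log x=\sum_{m\in\langle P\rangle}\psi_P(x/m)+\int_1^x\Psi_P(t)\frac{dt}t.\tag{1}$$
The sum is $O(xZ_P)$ and the integral is at most $x$. Hence, uniformly in $P$,
$$\Psi_P(x)\ll \frac{xZ_P}{\log2x}\qquad(x\ge1).\tag{2}$$
Since $L\ll\log(2d)\log(2N/d)$ for $1\le d\le N$, it follows that
$$\Psi_P(N/d)\ll\frac{NZ_P}{L}\cdot\frac{\log2d}{d}\qquad(d\ge1).\tag{3}$$

We may assume that $y$ exceeds a large absolute constant and that $y<N$.

**Pruning.** Write $A_p=\{a/p:a\in A,\ p\mid a\}$. While some prime $p>y$ satisfies $0<|A_p|<p^{-4/3}|A|$, delete the multiples of $p$ from $A$. Each prime is used at most once, so we lose a proportion $O(y^{-1/3})$ of $A$. Do the same for $B$, and keep the names $A,B$. We still have $|A||B|\gg N^2/L$.

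Let $P_1$ consist of $S_y$ and all primes dividing an element of $A$. Define $Q_1$ likewise from $B$. Let $C=(P_1\cap Q_1)\setminus S_y$, and put
$$D_A=NZ_{P_1}/L,\qquad D_B=NZ_{Q_1}/L.$$
By (2), $|B|\ll D_B$. By Mertens' theorem, $Z_{P_1}Z_{Q_1}\ll LZ_C\log y$, so
$$D_AD_B\ll Z_C\,|A||B|\log y.\tag{4}$$

**There are few common primes.** The rectangles $A_p\times B_p$ are pairwise disjoint. Indeed, if $(s,t)$ lies in the rectangles of both $p$ and $q$, then $(ps,pt)$ and $(qs,qt)$ are elements of $A\times B$ with the same quotient, so $p=q$.

Let $z\ge y$. For $p\in C\cap(z,2z]$, the rectangle has at least $(2z)^{-8/3}|A||B|$ elements. All these rectangles lie in one set of size $\Psi_{P_1}(N/z)\Psi_{Q_1}(N/z)$. By (3) and (4),
$$|C\cap(z,2z]|\ll Z_C\,z^{2/3}\log^3z.\tag{5}$$

Since $C\subset(y,\infty)$, dyadic summation gives $\sum_{p\in C,\,p>z}1/p\ll Z_Cz^{-1/4}$ for every $z\ge2$. Take $z=(2Z_C)^4$ and apply Mertens' theorem to the primes up to $z$. This gives $Z_C\ll\log(2Z_C)$, and therefore $Z_C\ll1$.

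**Removing the common primes.** Now (4) and $|B|\ll D_B$ give $D_A\ll|A|\log y$. By (3) and (5), the number of elements of $A$ with a prime factor in $C$ is at most
$$\sum_{p\in C}\Psi_{P_1}(N/p)\ll D_A\sum_{p\in C}\frac{\log p}p\ll|A|\,y^{-1/3}\log^5y\ll|A|\,y^{-1/4}.$$
Delete these elements. Take $P=P_1\setminus(S_y\cup C)$, and let $Q$ consist of the other primes in $(y,N]$. ∎

## 4. Partitions of the primes

**Proposition 4.** Fix a finite set $S$ of primes, $K\ge1$ and $\varepsilon>0$. For all sufficiently large $N$ the following hold, where $P\sqcup Q$ denotes a partition of $S_N\setminus S$.

(i) For every such partition and all $x,x'\in[N/K,N]$,
$$\Psi_P(x)\Psi_Q(x')\le(\Gamma+\varepsilon)\frac{xx'}{Z_SL}.$$

(ii) There is a partition such that, for all $x,x'\in[N/K,N]$,
$$\Psi_P(x)\Psi_Q(x')\ge(\Gamma-\varepsilon)\frac{xx'}{Z_SL}.$$

One difficulty is that $x$ and $x'$ may differ, while $\Psi_P(x)/x$ need not vary slowly. Lemma 5 shows that, in the continuous model, at least one side of every partition does vary slowly.

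### 4.1 The continuous model

Let $\nu_T$ be the law of $X_T$. Then $\omega_T=1_T*\nu_T$, and
$$\mathbb EX_T=|T|,\qquad|\widehat{\nu_T}(\xi)|=\exp\Big(-\int_T(1-\cos\xi t)\frac{dt}t\Big),$$
where $|T|$ is Lebesgue measure. For Borel $F\ge0$, the Mecke formula for Poisson processes gives
$$\mathbb E[X_TF(X_T)]=\int_T\mathbb EF(X_T+t)\,dt=\int F(s)\,\omega_T(s)\,ds.$$
Hence
$$\nu_T\text{ has density }\omega_T(s)/s\text{ on }(0,\infty).\tag{6}$$
It may also have an atom at $0$.

Let $0<u\le1$. The event $u-X_T\in T$ implies the same event with $T$ replaced by $T\cap(0,u]$. As $\mu$ is invariant under dilations, every partition $T\sqcup T'=(0,1]$ satisfies
$$\omega_T(u)\,\omega_{T'}(u)\le e^{-\gamma}\Gamma.\tag{7}$$

**Lemma 5.** Let $0<\rho<1/2$. Let $T,T'\subseteq(0,1]$ be disjoint Borel sets whose union contains $(\rho^8,1]$. Then some $W\in\{T,T'\}$ satisfies
$$d_{\rm TV}(X_W,X_W+h)\ll\rho^{1/10}\qquad\text{for all }|h|\le\rho^9,$$
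where $d_{\rm TV}$ is the total variation distance between the laws.

*Proof.* Put $\Lambda=\log(1/\rho)$. We first find $W$ with
$$\mu(W\cap(\rho,1])\ge\Lambda/10,\qquad|\widehat{\nu_W}(\xi)|\ll\rho^{4/5}\quad(|\xi|\ge\rho^{-8}).\tag{8}$$
We use the bound $\int_\delta^1\cos(\xi t)\,dt/t=O(1)$, valid for $0<\delta\le 1$ and $|\xi|\delta\ge1$.

By symmetry, assume $\mu(T\cap(\rho^8,1])\ge4\Lambda$. We have
$$\max(\cos\theta,0)\le\tfrac12(\cos\theta+\tfrac12)^2=\tfrac38+\tfrac12\cos\theta+\tfrac14\cos2\theta.$$
So for $|\xi|\ge\rho^{-8}$,
$$\int_T(1-\cos\xi t)\,d\mu\ge4\Lambda-3\Lambda-O(1).$$
If $\mu(T\cap(\rho,1])\ge\Lambda/10$, then $W=T$ satisfies (8). Otherwise $\mu(T'\cap(\rho,1])\ge9\Lambda/10$, and
$$\int_{T'}(1-\cos\xi t)\,d\mu\ge\int_\rho^1(1-\cos\xi t)\,d\mu-\frac{2\Lambda}{10}=\frac45\Lambda-O(1).$$
In this case $W=T'$ satisfies (8).

Now let $0\le h\le\rho^9$. For $|\xi|\le\rho^{-8}$ we have $|e^{i\xi h}-1|\le\rho$. Plancherel's theorem, (8) and $\|1_W\|_2\le1$ therefore give
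$$\|\omega_W(\cdot+h)-\omega_W\|_2\ll\rho^{4/5}.$$
By Cauchy–Schwarz,
$$\int_{\rho/2}^\infty\Big|\frac{\omega_W(s+h)}{s+h}-\frac{\omega_W(s)}s\Big|\,ds\ll\rho^{4/5}\rho^{-1/2}+\frac h\rho\ll\rho^{3/10}.$$
By (6), this compares the laws of $X_W-h$ and $X_W$ on $(\rho/2,\infty)$. Each law gives the rest of the line mass at most $\mathbb P(X_W\le\rho)$. That event requires $\Pi$ to have no point in $W\cap(\rho,1]$, so by (8) its probability is at most $\rho^{1/10}$. Finally, the distance in the lemma does not depend on the sign of $h$. ∎

### 4.2 From primes to the model

Put $z_0=e^{\sqrt L}$. For primes $z_0<p\le N$ define
$$\tau_p=\exp\Big(-\sum_{p<q\le N,\ q\text{ prime}}\frac1q\Big),\qquad I_p=(\tau_pe^{-1/p},\tau_p].$$
These intervals partition an interval $(\tau,1]$ with $\tau\sim L^{-1/2}$, and $\mu(I_p)=1/p$. By the prime number theorem, the sum defining $\tau_p$ equals $\log(L/\log p)+O(L^{-3})$. Hence
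$$Lt=\log p+O(L^{-2})\qquad(t\in I_p).\tag{9}$$
For $P\subseteq S_N$, let $T(P)=\bigcup_{p\in P,\,p>z_0}I_p$.

**Lemma 6.** Fix $K$. Uniformly for $P\subseteq S_N$ and $x\in[N/K,N]$,
$$\Psi_P(x)=\frac{xZ_P}L\Big(\mathbb E\,\omega_{T(P)}(1-H)+o(1)\Big).$$
Here $H=H(P,x)\ge0$ is a random variable, independent of $\Pi$, with $\mathbb EH=o(1)$ uniformly.

*Proof.* Write $T=T(P)$. Let $m$ be a random element of $\langle P\rangle$ with $\mathbb P(m=n)=1/(nZ_P)$, and put $\phi(t)=e^{-t}\psi_P(e^t)$. By (2), the integral in (1) is $O(xZ_P/L)$. Thus
$$\frac{L\,\Psi_P(x)}{xZ_P}=\mathbb E\,\phi(\log x-\log m)+o(1).\tag{10}$$

Let $\eta$ be an independent exponential variable of mean $1$, and put
$$g(t)=\mathbb P\Big(\frac{t-\eta}L\in T\Big)=e^{-t}\int_{-\infty}^t1_T(s/L)\,e^s\,ds.$$
Both $\phi$ and $g$ are uniformly bounded and vanish for $t\le0$. The function $g$ is $1$-Lipschitz.

We compare them. By (9) and $\mu(I_p)=1/p$,
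$$\int_{LI_p}e^s\,ds=(1+O(L^{-2}))\log p.$$
Sum this over $p\in P$ with $z_0<p\le e^t$. By (9), the union of these intervals $LI_p$ differs from $LT\cap(-\infty,t]$ only within distance $O(L^{-2})$ of $t$. The primes up to $z_0$ and the higher prime powers contribute $O(z_0+e^{t/2})$ to $\psi_P(e^t)$. Hence $\phi(t)=g(t)+o(1)$ uniformly for $t\ge2\sqrt L$.

By (2) and dyadic summation, $\mathbb P(x/z_0^2<m\le x)\ll L^{-1/2}$. We may therefore replace $\phi$ by $g$ in (10).

Write $m=m_1m_2$, where $m_1$ is the part composed of primes up to $z_0$. The exponents of the primes $p\in P$ in $m$ are independent geometric variables. Each is within $O(p^{-2})$ in total variation of a Poisson variable of mean $1/p$. So we can couple $m_2$ with $\Pi$, independently of $m_1$, such that with probability $1-o(1)$ the exponent of every $p\in P$ with $p>z_0$ equals the number of points of $\Pi$ in $I_p$.

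The expected number of points in $(\tau,1]$ is $O(\log L)$. So (9) shows that $\log m_2-LX_T\to0$ in probability, uniformly in $P$. Since $g$ is bounded and Lipschitz, (10) equals
$$\mathbb E\,g(\log x-\log m_1-LX_T)+o(1)=\mathbb E\,\omega_T(1-H)+o(1),$$
where
$$H=\frac{\log(N/x)+\log m_1+\eta}L.$$
Finally, $\mathbb E\log m_1\le\sum_{p\le z_0}\frac{\log p}{p-1}\ll\sqrt L$, so $\mathbb EH=o(1)$. ∎

### 4.3 Proof of Proposition 4

By Mertens' theorem, $Z_PZ_Q\sim e^\gamma L/Z_S$. Lemma 6 gives
$$\frac{Z_SL}{xx'}\,\Psi_P(x)\Psi_Q(x')=e^\gamma\,\mathbb E\,\omega_{T(P)}(1-H)\;\mathbb E\,\omega_{T(Q)}(1-H')+o(1).\tag{11}$$

**(i)** Fix a small $\rho$. Put $T=T(P)$, $T'=T(Q)$ and $R=(0,\tau]$. For large $N$ these sets partition $(0,1]$, and $\tau<\rho^8$. By symmetry, suppose that Lemma 5 holds with $W=T$.

The variable $X_R$ is independent of $X_T$ and has mean $\tau=o(1)$. So $X_R\le\rho^9/2$ with probability $1-o(1)$. For $h,h'\in[0,\rho^9/2]$, conditioning on $X_R$ and applying Lemma 5 gives
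$$\begin{aligned}\omega_T(1-h)&\le\mathbb P(1-h'-X_R-X_T\in T)+O(\rho^{1/10})+o(1)\\&\le\omega_{T\cup R}(1-h')+O(\rho^{1/10})+o(1).\end{aligned}$$
Multiply by $\omega_{T'}(1-h')$ and apply (7). Since $H,H'\le\rho^9/2$ with probability $1-o(1)$, the right side of (11) is at most $\Gamma+O(\rho^{1/10})+o(1)$. This proves (i).

**(ii)** Choose a partition $T\sqcup T'=(0,1]$ with $e^\gamma\omega_T(1)\omega_{T'}(1)>\Gamma-\varepsilon/2$. We first make $T$ regular.

Approximating in each dyadic block, choose sets $T_n\subseteq(0,1]$ such that:

- $T_n$ is a union of intervals $(a,b]$ whose endpoints accumulate at most at $0$;
- $\mu(T\triangle T_n)\to0$;
- $1\notin T\triangle T_n$.

Then $\mathbb P(X_T\ne X_{T_n})\to0$. Also $\mathbb P(1-X_T\in T\triangle T_n)\to0$, by (6) and the third condition. Hence $\omega_{T_n}(1)\to\omega_T(1)$, and the same holds for the complements.

We may thus assume that $1_T$ and $1_{T'}$ are locally constant on $(-\infty,1]\setminus D$, where $D$ is a countable compact set with $0\in D\subset[0,1)$. By (6), almost surely $1-X_T\notin D$.

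Let $P=\{p\in S_N\setminus S:(\log p)/L\in T\}$, and let $Q$ be the rest of $S_N\setminus S$. By (9), $T(P)\triangle T$ lies in an $o(1)$-neighbourhood of $D$. In particular
$$\mathbb E|X_{T(P)}-X_T|\le|T(P)\triangle T|\to0.$$
So $1-H-X_{T(P)}$ is at most $1$ and tends in probability to $1-X_T$, uniformly in $x$. It follows that, with probability $1-o(1)$,
$$1_{T(P)}(1-H-X_{T(P)})=1_T(1-X_T).$$
Thus $\mathbb E\,\omega_{T(P)}(1-H)\to\omega_T(1)$. The same argument applies to $Q$ and $T'$, and (11) proves (ii). ∎

## 5. The limit exists

**Lower bound.** Fix a system $(\mathcal U,\mathcal V)$ over $S$. Let $K$ exceed all the $u_i$ and $v_j$, and take $P,Q$ from Proposition 4(ii).

For each $r\in\langle P\rangle\cap[1,N]$, choose $U\in\mathcal U$ maximising $|U\cap[1,N/r]|$, and put the integers $rs$ with $s\in U\cap[1,N/r]$ into $A$. Construct $B$ in the same way from $Q$ and $\mathcal V$.

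Since $P,Q,S$ are disjoint, a product $(rs)(r's')$ determines $r$, $r'$ and $ss'$. It then determines $s$ and $s'$, by the definition of a system. So $(A,B)$ is UF, and
$$|A||B|=\sum_{i,j}\Psi_P(N/u_i)\Psi_Q(N/v_j)\ge(\Gamma-\varepsilon)\frac{w(\mathcal U)w(\mathcal V)}{Z_S}\cdot\frac{N^2}L.$$
Hence $\liminf c(N)\ge\kappa\Gamma$.

**Upper bound.** Fix a large $y$, and let $(A,B)$ attain $M(N)$. For large $N$, Theorem 1 shows that Theorem 3 applies. Take $P,Q$ from that theorem, and let $A^*,B^*$ be the sets left after removing the exceptional elements.

For $r\in\langle P\rangle$, put $A(r)=\{s\in\langle S_y\rangle:rs\in A^*\}$. Define $B(r')$ similarly for $r'\in\langle Q\rangle$. The collections $\mathcal U=\{A(r)\}$ and $\mathcal V=\{B(r')\}$ form a system over $S_y$. If $|A(r)|\ge i$, then $r\le N/u_i$. Therefore
$$|A^*||B^*|\le\sum_{i,j}\Psi_P(N/u_i)\Psi_Q(N/v_j).$$

By Proposition 4(i), the terms with $u_i,v_j\le K$ contribute at most $(\Gamma+\varepsilon)\kappa(S_y)N^2/L$. By (3) and $Z_PZ_Q\ll L$, the other terms contribute
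$$\ll\frac{N^2}L\Big(\sum_{s\in\langle S_y\rangle}\frac{\log2s}s\Big)\Big(\sum_{s\in\langle S_y\rangle,\ s>K}\frac{\log2s}s\Big).$$
Here we used that the $u_i$ are distinct, as are the $v_j$. The first series converges, so the second tends to $0$ as $K\to\infty$. Let $N\to\infty$, and then $K\to\infty$ and $\varepsilon\to0$. We obtain
$$\limsup c(N)\le\big(1+O(y^{-1/4})\big)\,\kappa(S_y)\,\Gamma.$$
Since $\kappa(S_y)\le\kappa$, letting $y\to\infty$ proves that $\lim c(N)=\kappa\Gamma$.

## 6. The numerical upper bound

Clearly $\Gamma\le e^\gamma<1.782$. To finish the proof of Theorem 2, it suffices to show that $\kappa<8.07$.

Take a system over $S$ with value $\lambda=w(\mathcal U)w(\mathcal V)/Z_S>0$. Choose a step function $U(x)$ whose value at $x$ is a largest set of the form $U\cap[1,x]$ with $U\in\mathcal U$. Choose $V(x)$ similarly. For $p\in S$, define $\alpha_p$ by
$$\alpha_p\,w(\mathcal U)=\int_1^\infty|\{s\in U(x):p\mid s\}|\frac{dx}{x^2},$$
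and define $\beta_p$ from $V(x)$ in the same way.

**Removing a prime.** Delete the multiples of $p$ from every $U\in\mathcal U$. Replace each $V\in\mathcal V$ by all the sets $\{s:p\nmid s,\ p^js\in V\}$, $j\ge0$. This gives a system $(\mathcal U',\mathcal V')$ over $S\setminus\{p\}$ with
$$w(\mathcal U')\ge(1-\alpha_p)w(\mathcal U),\qquad w(\mathcal V)\le\sum_{j\ge0}p^{-j}w(\mathcal V').$$
Together with the symmetric statement, this shows
$$\lambda\big(1-\min(\alpha_p,\beta_p)\big)\le\kappa(S\setminus\{p\}).\tag{12}$$

**Finding a prime to remove.** Let $n_z(x,x')$ count the pairs in $U(x)\times V(x')$ with greatest common divisor at least $z$. Such a pair is determined by its reduced fraction $s/t$, which has $s\le x/z$ and $t\le x'/z$. Put $G_S=\prod_{p\in S}(1+1/p)$. For $z\ge1$,
$$\iint n_z(x,x')\frac{dx\,dx'}{(xx')^2}\le\frac1{z^2}\sum_{\substack{s,t\in\langle S\rangle\\ \gcd(s,t)=1}}\frac1{st}=\frac{Z_SG_S}{z^2}.$$
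Taking $z=1$ gives $\lambda\le G_S$. A pair with $\ell$ common prime factors of size at least $z$ is counted by each of $n_z,n_{z^2},\dots,n_{z^\ell}$. So for $z>1$,
$$\lambda\sum_{p\in S,\ p\ge z}\alpha_p\beta_p\le\frac{G_S}{z^2-1}.\tag{13}$$

**Induction on $|S|$.** Let $\kappa_k=\sup_{|S|\le k}\kappa(S)$. The system $\mathcal U=\mathcal V=\{\{1\}\}$ over the empty set shows that $\kappa_k\ge1$. Since
$$\prod_{p<100}(1+1/p)=5.061\ldots,$$
we have $\kappa_{25}<5.07$.

The $j$th prime satisfies $p_j>3j$ for $j\ge12$, because $p_{12}=37$, $p_{13}=41$ and $p_{j+2}\ge p_j+6$ in this range. Suppose $|S|=k>25$. Then
$$G_S\le5.07\prod_{25<j\le k}\Big(1+\frac1{3j}\Big)\le5.07\,(k/25)^{1/3}.$$
The primes of $S$ from the $\lceil2k/3\rceil$th onwards number at least $k/3$, and each is at least $2k+1$. By (13) with $z=2k+1$, one of them satisfies
$$\lambda\alpha_p\beta_p\le\frac{3G_S}{4k^3}\le\epsilon_k^2,\qquad\text{where }\epsilon_k=1.95\cdot25^{-1/6}k^{-4/3}.$$
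By (12), $\lambda\le\kappa_{k-1}+\epsilon_k\sqrt\lambda$. Solving this quadratic inequality and using $\epsilon_k<0.016$ gives
$$\sqrt{\kappa_k}\le\sqrt{\kappa_{k-1}}+\frac{\epsilon_k}2+\frac{\epsilon_k^2}8\le\sqrt{\kappa_{k-1}}+0.502\,\epsilon_k.$$
Comparison with an integral gives $\sum_{k>25}\epsilon_k\le1.95\cdot\frac35=1.17$. Therefore
$$\sqrt\kappa\le\sqrt{5.07}+0.502\cdot1.17<2.84.$$
Thus $\kappa<8.07$ and $\kappa\Gamma<14.4$. With Theorem 1 and Section 5, this proves Theorem 2. ∎
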